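\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\stat}[1]{\subsection*{#1}}

\begin{document}

\title{A hyponormal operator which is not reflexive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cyclic, invertible, pure hyponormal operator $T$ is constructed so that
every invariant subspace of $T$ is invariant under $T^{-1}$, although
$T^{-1}$ is not a weak limit of polynomials in $T$. Thus the theorem of Olin
and Thomson on the reflexivity of subnormal operators does not extend to
hyponormal operators. The example is assembled from the operators with
rank-one self-commutator attached to perforated disks. We derive the
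necessary estimates from the Hilbert space factorization of the exponential
kernel of these sets.
\end{abstract}

\maketitle

\section{Introduction}

In [P], Putinar investigated the extremal solutions of the planar
$L$-problem of moments by means of an exponential kernel and of the
hyponormal operator which factors it. There, operator theory is used to prove
statements about functions. We use the same correspondence in the opposite
direction, and we show with its help that a hyponormal operator need not be
reflexive.

Let us state the problem. For a bounded operator $T$ on a complex Hilbert
space, let $\mathcal W(T)$ be the closure of the polynomials in $T$ in the
weak operator topology. One calls $T$ {\it reflexive} if $\mathcal W(T)$
contains every operator which leaves invariant all closed invariant subspaces
of $T$. In other words, an operator which can be approximated by polynomials
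in $T$ on each single vector should admit such an approximation on each
finite set of vectors.

Normal operators are reflexive by a theorem of Sarason [S]. So are isometries
(Deddens [D]), quasinormal operators (Wogen [W1]) and finally all subnormal
operators (Olin and Thomson [OT]). Olin and Thomson also proved that, for
subnormal $T$, every weakly continuous linear functional on $\mathcal W(T)$
has the form $A\mapsto\la Ax,y\ra$. The next class in this hierarchy consists
of the {\it hyponormal} operators, those with $[T^*,T]=T^*T-TT^*\geq0$. Brown
[B] found invariant subspaces for hyponormal operators with thick spectrum,
and the theorem of Brown and Chevreau [BC] gives reflexivity for contractions
with an isometric $H^\infty$ functional calculus. To our knowledge, the
reflexivity of a general hyponormal operator has remained undecided. A
positive answer would have contained the existence of invariant subspaces in
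this class, for which see the recent discussion in [MT].

The answer is negative. We prove in Theorem 5.1 that {\it there is a cyclic,
invertible, pure hyponormal operator $T$ such that $T^{-1}$ leaves invariant
every invariant subspace of $T$, and yet $T^{-1}\notin\mathcal W(T)$.} The
self-commutator of $T$ has arbitrarily small trace. The second theorem of
Olin and Thomson fails for the same operator. The closest earlier examples
known to us are those of Wogen [W2] and of Larson and Wogen [LW], which
concern general Hilbert space operators. From the latter we take the plan of
arranging an approximation which succeeds on every vector and fails on a pair
of vectors.

Our tool is the kernel
$$
E_G(z,\ov w)=\exp\Big(\frac{-1}{\pi}\int_G
\frac{dA(\zeta)}{(\zeta-z)(\ov\zeta-\ov w)}\Big),\qquad(z\neq w),
$$
where $G$ is a bounded measurable subset of $\C$ and $dA$ is the area
measure. Two of its properties are basic in [P]. First, $1-E_G$ is the Gram
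kernel of a local resolvent of a hyponormal operator with rank-one
self-commutator. Second, $E_G$ is multiplicative in $G$, so that it can be
compared with the explicit kernel of a disk. We apply both to a disk from
which a set of small area has been removed. The vectors of the corresponding
Hilbert space then satisfy the Cauchy--Riemann equation across the removed
set, with an error governed by the square root of its area, whatever its
shape.

This allows us to import an elementary fact of function theory. The sum
$|e^z|+|e^{-z}|$ is comparable to $e^{|\re z|}$. On the other hand, a single
analytic function bounded by $e^{|\re z|}$ on a large disk either vanishes
somewhere, or is somewhere much smaller than this bound. (The use of two
analytic functions to attain a weight is familiar from [RU].) Hence a given
vector tolerates the poles of a rational function, provided that we place
them in suitable holes of the spectrum. No such position exists for the pair
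of vectors corresponding to $e^z$ and $e^{-z}$.

Section 2 recalls the factorization of the exponential kernel and contains
the area estimate. Section 3 deals with the resolvent at the center of a
small hole. In Section 4 we combine finitely many perforated disks, and we
obtain a quantitative gap between one vector and two vectors. The operator
$T$ is constructed in Section 5.

\section{The exponential kernel of a perforated disk}

We begin with notation and with some known facts, for which our general
reference is [MP]. The open disk of center $a$ and radius $r$ is $D(a,r)$,
the area of a set $G$ is $|G|$, and $\db=\partial/\partial\ov z$. The space
of functions analytic in a neighbourhood of a closed disk $\ov D$ is
$\mathcal O(\ov D)$. Scalar products are linear in the first variable,
$(\xi\otimes\xi)v=\la v,\xi\ra\xi$, and $[v]_T$ is the smallest closed
$T$-invariant subspace containing $v$. We shall use the Cauchy--Pompeiu
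formula
\begin{equation}\label{CP}
\psi(z)=\frac1\pi\int\frac{\db\psi(\zeta)}{z-\zeta}\,dA(\zeta),
\qquad(\psi\in C_c^\infty(\C)).
\end{equation}

A hyponormal operator is {\it pure} if it has no normal direct summand. The
class of pure hyponormal operators is stable under non-constant affine
functions, bounded direct sums and restrictions to invariant subspaces. The
norm of a hyponormal operator $T$ equals its spectral radius, and
\begin{equation}\label{res}
\|(T-w)^{-1}\|=\dist(w,\sigma(T))^{-1},\qquad(w\notin\sigma(T)).
\end{equation}
In particular, if $\sigma(T)$ lies in a closed disk $\ov D$, von Neumann's
inequality gives
\begin{equation}\label{vN}
\|f(T)\|\leq\max_{\ov D}|f|,\qquad(f\in\mathcal O(\ov D)).
\end{equation}

The next theorem combines Pincus' realization of principal functions with
Clancey's extension of the factorization to the whole plane. See [C1], [MP]
Chapter XI, or the summaries in [C2] and [P] \S3.

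\stat{Theorem 2.1. (Pincus, Clancey)} {\it Let $G\subset\C$ be a bounded
measurable set of positive area. There is a pure hyponormal operator $T$ on a
separable Hilbert space, with
$$
[T^*,T]=\xi\otimes\xi,\qquad\pi\|\xi\|^2=|G|,\qquad\sigma(T)\subset\ov G,
$$
and there is a weakly continuous vector valued function $u$ on $\C$, such
that $(T^*-\ov z)u(z)=\xi$, $\|u(z)\|\leq1$ and}
\begin{equation}\label{fac}
E_G(z,\ov w)=1-\la u(w),u(z)\ra,\qquad(z\neq w).
\end{equation}

We call $T$ {\it the operator attached to} $G$. Note that (\ref{fac}) implies
$|E_G|\leq2$. For a disk $D=D(a,r)$ one has (see [C2] \S2):
\begin{equation}\label{disk}
E_D(z,\ov w)=\frac{|z-w|^2}{r^2-(z-a)(\ov w-\ov a)},\qquad(z,w\in D).
\end{equation}

To a test function $\psi\in C_c^\infty(\C)$ we associate the vector
$$
y(\psi)=\int\ov{\db\psi(z)}\,u(z)\,dA(z),
$$
which depends antilinearly on $\psi$. These vectors come from the
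distributional model of $T$ described in [MP], and parts a), b) below belong
to that theory. Part c) is the estimate on which our construction rests.

\stat{Proposition 2.2.} {\it Let $D$ be a disk of radius at most $1$, let
$K\subset\ov D$ be a compact set of positive area and let $T$ be the operator
attached to $K$. For $\psi\in C_c^\infty(\C)$, $f\in\mathcal O(\ov D)$ and
$\theta\in C_c^\infty(D)$ we have:\medskip

a). $\|y(\psi)\|\leq\|\db\psi\|_1$ and $T^*y(\psi)=y(z\psi)$;\medskip

b). $\la f(T)\xi,y(\psi)\ra=\int_Kf\psi\,dA$;\medskip

c). $\|y(\db\theta)\|^2\leq16\pi\,\|\db^2\theta\|_\infty^2\,|D\setminus K|$.}
\bigskip

{\it Proof.} Part a) follows from $\|u(z)\|\leq1$,
$T^*u(z)=\ov zu(z)+\xi$ and $\int\db\psi\,dA=0$.

We have $\ov wu(w)\to-\xi$ as $w\to\infty$. Comparing the terms of order
$1/\ov w$ in (\ref{fac}), we find
$$
\la\xi,u(z)\ra=\frac1\pi\int_K\frac{dA(\zeta)}{\zeta-z},\qquad(z\in\C).
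$$
Together with (\ref{CP}), this proves b) for $f=1$. By a) it holds for
polynomials, and by Taylor expansion for all $f\in\mathcal O(\ov D)$.

To prove c), we use (\ref{fac}) and $\int\db^2\theta\,dA=0$ to write
$$
\|y(\db\theta)\|^2=-\iint\db^2\theta(z)\,\ov{\db^2\theta(w)}\,
E_K(z,\ov w)\,dA(z)dA(w).
$$
The kernel (\ref{disk}) is smooth on $D\times D$ and it is annihilated by
$\db_z^2$. Hence we may replace $E_K$ by $E_K-E_D$ in this integral. Now
$E_K-E_D=E_K(1-E_{D\setminus K})$. If $|e^{-s}|\leq2$, then
$|1-e^{-s}|\leq2|s|$. Since both $E_K$ and $E_{D\setminus K}$ are bounded by
$2$, it follows that
$$
|E_K(z,\ov w)-E_D(z,\ov w)|\leq\frac4\pi\int_{D\setminus K}
\frac{dA(\zeta)}{|\zeta-z||\zeta-w|}.
$$
We integrate over $z,w\in D$ and use $\int_D|\zeta-z|^{-1}dA(z)\leq2\pi$.
This gives c).\qed

\section{The resolvent in a small hole}

In this section we estimate convex combinations of resolvents. A {\it
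probability vector} on a finite set $\Lambda$ is a family
$c=(c_w)_{w\in\Lambda}$ of non-negative numbers with sum $1$. We first note
that the terms of such a combination are almost orthogonal.

\stat{Lemma 3.1.} {\it Let $T$ be hyponormal. Let $\Lambda$ be a finite set
whose points have mutual distances at least $d>0$, and assume that
$\dist(\Lambda,\sigma(T))\geq\delta>0$. For every vector $v$ and every
probability vector $c$ on $\Lambda$,}
$$
\delta^2\Big\|\sum_wc_w(T-w)^{-1}v\Big\|^2\leq
\delta^2\sum_wc_w^2\|(T-w)^{-1}v\|^2+\frac{2\delta}{d}\|v\|^2.
$$

{\it Proof.} For arbitrary vectors $e,e'$ we have
\begin{equation}\label{orth}
(w'-w)\la e,e'\ra=\la(T-w)e,e'\ra-\la e,(T-w')^*e'\ra.
\end{equation}
Take $e=(T-w)^{-1}v$ and $e'=(T-w')^{-1}v$, with $w\neq w'$. Both have norm
at most $\|v\|/\delta$, and $\|(T-w')^*e'\|\leq\|(T-w')e'\|=\|v\|$. Therefore
$|\la e,e'\ra|\leq2\|v\|^2/(\delta d)$, and it remains to expand the
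square.\qed\bigskip

We now return to a perforated disk. By a {\it radial bump} we mean a
non-negative function $\psi(z)=\beta(|z|^2)$ of integral $1$, where $\beta$
is smooth and compactly supported. We put $\psi_w(z)=\psi(z-w)$. In view of
Proposition 2.2, the number $\la v,y(\psi_w)\ra$ plays the role of the value
of the vector $v$ at the point $w$. This value controls $(T-w)^{-1}v$, up to
errors which are square summable over the holes.

\stat{Proposition 3.2.} {\it Let $D$ be a disk of radius $1$ and let
$\Lambda\subset D$ be a finite set with $\dist(\Lambda,\partial D)>\tau$. Let
$\psi$ be a radial bump supported in $D(0,\tau)$, and put
$M=1+\|\db\psi\|_1$. Let $T$ be the operator attached to a compact set
$K\subset\ov D$ with $\dist(\Lambda,K)\geq\delta>0$. Then
$$
\delta^2\sum_wc_w^2\|(T-w)^{-1}v\|^2\leq
2\sum_wc_w^2|\la v,y(\psi_w)\ra|^2+2(M^2+o(1))\max_wc_w^2\,\|v\|^2
$$
for all vectors $v$ and all real numbers $c_w$. Here, for fixed $D,\Lambda$
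and $\psi$, the term $o(1)$ tends to zero with $\delta+|D\setminus K|$,
uniformly in the other data.}\bigskip

{\it Proof.} Put $k_w=y(\psi_w)$. We have $(z-w)\psi_w=\db\theta_w$, where
$$
\theta_w(z)=-\int_{|z-w|^2}^\infty\beta(s)\,ds
$$
belongs to $C_c^\infty(D)$. Thus Proposition 2.2 gives
$$
\|k_w\|\leq M-1,\qquad\|(T-w)^*k_w\|=o(1),\qquad
\la\xi,k_w\ra=\int_K\psi_w\,dA=1+o(1).
$$

We may assume $v\neq0$. Let $e_w$ be the unit vector in the direction of
$(T-w)^{-1}v$ and let $\eta_w=\delta(T^*-\ov w)^{-1}e_w$. Then, using
(\ref{res}),
$$
\la v,\eta_w\ra=\delta\|(T-w)^{-1}v\|,\qquad\|\eta_w\|\leq1,\qquad
\|(T-w)^*\eta_w\|=\delta.
$$
Define $\eta'_w=\eta_w-\la\eta_w,\xi\ra k_w$. Since $\|\xi\|\leq1$, we have
$\|\eta'_w\|\leq M$ and
\begin{equation}\label{split}
\delta\|(T-w)^{-1}v\|\leq|\la v,k_w\ra|+|\la v,\eta'_w\ra|.
\end{equation}
Moreover $\|(T-w)^*\eta'_w\|=o(1)$ and $\la\eta'_w,\xi\ra=o(1)$. The
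self-commutator being $\xi\otimes\xi$, we deduce that
$$
\|(T-w)\eta'_w\|^2=\|(T-w)^*\eta'_w\|^2+|\la\eta'_w,\xi\ra|^2=o(1).
$$
By (\ref{orth}), $\la\eta'_w,\eta'_{w'}\ra=o(1)$ for $w\neq w'$. The Gram
matrix of the vectors $\eta'_w$ has a fixed size, so its norm is at most
$M^2+o(1)$. Hence
$$
\sum_w|\la v,\eta'_w\ra|^2\leq(M^2+o(1))\|v\|^2.
$$
We square (\ref{split}), multiply by $c_w^2$ and sum over $w$.\qed

\section{Weighted sums of perforated disks}

Throughout this section $m\geq2$ is an integer, and $D_a=D(a,1)$ for a
Gaussian integer $a\in\Z[i]$. Each point of the plane belongs to at least one
and at most four of these disks. Let $\mathcal F_m$ be the set of analytic
functions $F$ in $D(0,2m)$ which satisfy $|F(z)|\leq e^{|\re z|}$. It is
compact for locally uniform convergence.

The following lemma selects the centers of the holes.

\stat{Lemma 4.1.} {\it There is $\tau=\tau(m)>0$ with the following property.
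For every $\epsilon>0$ there is a finite set $\Lambda\subset D(0,m)$, with
$N$ points, at distance greater than $\tau$ from all circles $\partial D_a$,
such that each $F\in\mathcal F_m$ admits a probability vector $c$ on
$\Lambda$ with}
$$
N\sum_wc_w^2|F(w)|^2e^{-2|\re w|}\leq2e^{-2m/3},\qquad
N\max_wc_w^2\leq\epsilon.
$$

{\it Proof.} Let $U$ be the disk $D(0,m)$ minus the circles $\partial D_a$,
let $\nu$ be the normalized area measure of $U$, and put
$\rho_F=|F|^2e^{-2|\re z|}$. We claim that
$$
\int\rho_F^{-1}\,d\nu>e^{2m/3},\qquad(F\in\mathcal F_m).
$$
If $F$ has a zero in $D(0,m)$, the integral is infinite. Otherwise
$\log|F|$ is harmonic there, and Jensen's inequality bounds the integral from
below by
$$
\exp\Big(2\int|\re z|\,d\nu-2\log|F(0)|\Big)\geq e^{8m/(3\pi)}>e^{2m/3}.
$$

By monotone convergence there are $\sigma>0$ and $\omega\in C_c(U)$,
$0\leq\omega\leq1$, such that
$J=\int\omega(\rho_F+\sigma)^{-1}d\nu>e^{2m/3}$. The function
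$\phi=J^{-1}\omega(\rho_F+\sigma)^{-1}$ satisfies
\begin{equation}\label{phi}
\phi\in C_c(U),\qquad\phi\geq0,\qquad\int\phi\,d\nu=1,\qquad
\int\phi^2\rho_F\,d\nu<e^{-2m/3}.
\end{equation}
For fixed $\phi$ the last condition is open in $F$. By compactness there is a
finite list of functions $\phi$ such that every $F\in\mathcal F_m$ satisfies
(\ref{phi}) with one of them. Let $L$ be the union of their supports, and
choose $\tau>0$ smaller than the distance from $L$ to the circles.

Take $\Lambda=L\cap\ell\,\Z[i]$, where $\ell>0$ is small, and put
$N_0=\pi m^2/\ell^2$. As $\ell\to0$ we have $N\leq(1+o(1))N_0$. Moreover, for
each $\phi$ in the list,
$$
\frac1{N_0}\sum_{w\in\Lambda}\phi(w)\to1,\qquad
\frac1{N_0}\sum_{w\in\Lambda}\phi(w)^2\rho_F(w)\to\int\phi^2\rho_F\,d\nu.
$$
The second limit is uniform in $F\in\mathcal F_m$, by equicontinuity. Given
$F$, let $c_w$ be proportional to $\phi(w)$, with $\phi$ as in (\ref{phi}).
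For small $\ell$, independent of $F$, the first inequality of the statement
holds. So does the second, because $N\max c_w^2=O(\ell^2)$.\qed\bigskip

Let $\Gamma\subset\C$ be an open set with $|\Gamma\cap D(0,4m)|<\pi$. For
$a\in\Z[i]$, $|a|\leq4m-1$, let $T_a$ be the operator attached to
$K_a=\ov{D_a}\setminus\Gamma$, and let $\xi_a$, $y_a(\psi)$ be the
corresponding vectors. We define
$$
S=S(m,\Gamma)=\bigoplus_aT_a,\qquad
x=\bigoplus_ae^{-|\re a|}e^{T_a}\xi_a.
$$
The operator $S$ is pure hyponormal, and
$\sigma(S)\subset\ov{D(0,4m)}\setminus\Gamma$.

We fix once and for all a function $\chi\in C_c^\infty(D(0,3))$ which equals
$1$ on $D(0,2)$, and we put $\chi^{(m)}(z)=\chi(z/m)$.

\stat{Theorem 4.2.} {\it There is an absolute constant $C$ with the following
property. For every $m\geq2$ there are a finite set $\Lambda\subset D(0,m)$,
with $N$ points, and a number $\delta_0>0$, such that the assertions below
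hold whenever $0<\delta<\delta_0$, $t=\delta\sqrt N$, and $\Gamma$ is an open
set with
$$
\bigcup_{w\in\Lambda}D(w,\delta)\subset\Gamma,\qquad
|\Gamma\cap D(0,4m)|\leq4t^2.
$$

a). $\|x\|\leq Cm$ and $\|e^{-2S}x\|\leq Cm$.\medskip

b). There are vectors $y,y'$ of norm at most $Ct$ such that
$$
\int_\Gamma f\,\db\chi^{(m)}\,dA=\la f(S)x,y\ra+\la f(S)e^{-2S}x,y'\ra,
\qquad(f\in\mathcal O(\ov{D(0,4m)})).
$$

c). For every $v\in[x]_S$ there is a probability vector $c$ on $\Lambda$
with}
$$
\Big\|\sum_wc_w(S-w)^{-1}v\Big\|\leq\frac{Ce^{-m/3}}{t}\,\|v\|.
$$

The point is that the product of the three bounds, $C^3me^{-m/3}$, does not
depend on $t$ and tends to zero as $m\to\infty$. We always take $\delta_0$ so
small that $4t^2<\pi$ and that the disks $D(w,\delta)$ lie in $D(0,m)$.
\bigskip

{\it Proof.} By (\ref{vN}), each vector $e^{-|\re a|}e^{\pm T_a}\xi_a$ has
norm at most $e$. There are $O(m^2)$ indices $a$, and a) follows.

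Fix $\omega\in C_c^\infty(D_0)$ with $\sum_{a\in\Z[i]}\omega(z-a)=1$. Put
$\chi_a(z)=\chi^{(m)}(z)\omega(z-a)$, so that
$\chi^{(m)}=\sum_{|a|\leq4m-1}\chi_a$. Define
$$
\theta_a=e^{|\re a|-z}\chi_a\quad(\re a\geq0),\qquad
\theta_a=e^{|\re a|+z}\chi_a\quad(\re a<0).
$$
The exponential factors are analytic and bounded by $e$ on $D_a$. Hence the
norms $\|\db^2\theta_a\|_\infty$ are bounded by an absolute constant. Let $y$
have the components $-y_a(\db\theta_a)$ for $\re a\geq0$ and zero otherwise.
Let $y'$ have the components $-y_a(\db\theta_a)$ for $\re a<0$ and zero
otherwise. By Proposition 2.2.b), the right hand side in b) equals
$$
-\sum_a\int_{K_a}f\,\db\chi_a\,dA
=-\int_{\C\setminus\Gamma}f\,\db\chi^{(m)}\,dA
=\int_\Gamma f\,\db\chi^{(m)}\,dA.
$$
By Proposition 2.2.c), $\|y\|^2+\|y'\|^2$ is at most an absolute constant
times $\sum_a|\Gamma\cap D_a|\leq16t^2$. This proves b).

We turn to c). Let $\tau$ be given by Lemma 4.1, fix a radial bump $\psi$
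supported in $D(0,\tau)$, and put $M=1+\|\db\psi\|_1$. Choose $\Lambda$ by
Lemma 4.1, with $\epsilon=M^{-2}e^{-2m/3}$. Fix also, independently of $m$, a
radial bump $\psi^0$ supported in $D(0,1/4)$, and put
$C_0=e\|\db\psi^0\|_1$. We show that c) holds for small $\delta$ as soon as
$$
C^2>16e^2C_0^2+2.
$$

The probability vectors form a compact set, so it is enough to consider
vectors $v=p(S)x$, with $p$ a polynomial. Suppose that the assertion is
false. Then there are $\delta_k\to0$ and admissible sets $\Gamma_k$, with
corresponding $t_k,S_k,x_k$, and unit vectors $v_k=p_k(S_k)x_k$ for which the
inequality in c) fails for every $c$.

Let $f_k$ be the function equal to $p_ke^z$ outside $\Gamma_k$ and to zero on
$\Gamma_k$. Denote the components of $v_k$ by $v_{k,a}$; we omit the
dependence of $T_a$ and $y_a$ on $k$. Proposition 2.2.b) yields
\begin{equation}\label{glue}
\int f_k\varphi\,dA=e^{|\re a|}\la v_{k,a},y_a(\varphi)\ra,
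\qquad(\varphi\in C_c^\infty(D_a)).
\end{equation}
The right hand side is bounded by $e^{|\re a|}\|\db\varphi\|_1$. After
passing to a subsequence, $f_k$ therefore converges in the sense of
distributions, on the union of the disks $D_a$, to a limit $F$. By
(\ref{glue}) and Proposition 2.2.c) we have $\db F=0$, so $F$ is an analytic
function. If $|z|<2m$ and $a$ is a Gaussian integer nearest to $z$, then
$D(z,1/4)\subset D_a$. Taking $\varphi=\psi^0_z$ and using the mean value
property, we get $|F(z)|\leq C_0e^{|\re z|}$. Thus $F/C_0\in\mathcal F_m$.
Let $c$ be the probability vector which Lemma 4.1 assigns to $F/C_0$.

For $w\in\Lambda\cap D_a$, relation (\ref{glue}) shows that
$$
\lim_k|\la v_{k,a},y_a(\psi_w)\ra|=e^{-|\re a|}|F(w)|
\leq e\,e^{-|\re w|}|F(w)|.
$$
For $w\in\Lambda\setminus D_a$ we have
$\delta_k\|(T_a-w)^{-1}\|\leq\delta_k/\tau\to0$. We apply Lemma 3.1 to $S_k$,
and then Proposition 3.2 to each $T_a$ and the set $\Lambda\cap D_a$. Since
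$\sum_a\|v_{k,a}\|^2=1$ and each $w$ lies in at most four disks, we obtain
\begin{align*}
\limsup_k\,t_k^2\Big\|\sum_wc_w&(S_k-w)^{-1}v_k\Big\|^2\\
&\leq8e^2N\sum_wc_w^2|F(w)|^2e^{-2|\re w|}+2M^2N\max_wc_w^2\\
&\leq(16e^2C_0^2+2)\,e^{-2m/3}.
\end{align*}
This contradicts the choice of $v_k$, and Theorem 4.2 is proved.\qed

\section{A non-reflexive hyponormal operator}

We are ready to prove the main result. Small copies of the operators
$S(m,\Gamma)$ will be placed in a sequence of annuli which converge to the
unit circle.

\stat{Theorem 5.1.} {\it For every $R>1$ there is a cyclic, invertible, pure
hyponormal operator $T$ on a separable Hilbert space $H$, with $\|T\|\leq R$
and $\|T^{-1}\|\leq1$, which has the following properties.\medskip

a). $T^{-1}v\in[v]_T$ for every $v\in H$.\medskip

b). There are vectors $X,X',Y,Y'\in H$ such that the functional
$$
\Phi(A)=\la AX,Y\ra+\la AX',Y'\ra
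$$
vanishes on all polynomials in $T$, while $\Phi(T^{-1})=-\pi$.\medskip

Consequently $T^{-1}$ leaves invariant all invariant subspaces of $T$ and
does not belong to $\mathcal W(T)$. In particular $T$ is not reflexive.}
\bigskip

By the Berger--Shaw inequality $\pi\operatorname{tr}[T^*,T]\leq|\sigma(T)|$,
valid for cyclic hyponormal operators [BS], the self-commutator of $T$ has
trace at most $R^2-1$.

For the proof we need a discrete form of (\ref{CP}).

\stat{Lemma 5.2.} {\it Let $P\in C_c^\infty(\C)$, let $0<s\leq1$ and let $B$
be the set of points $b\in s\Z[i]$ with $\db P(b)\neq0$. For $b\in B$ let
$\mu_b$ be a probability measure on $D(b,s/12)$, and put
$$
q_b(z)=\frac{s^2}{\pi}\,\db P(b)\int\frac{d\mu_b(w)}{z-w},\qquad
q=\sum_{b\in B}q_b.
$$
There is a constant $C_P$, depending only on $P$, such that
$C_P\,s\log(2/s)$ bounds $|q-P|$ outside $\bigcup_{b\in B}D(b,s/9)$, and
bounds $|q-q_b-P|$ on $\ov{D(b,s/3)}$ for each $b\in B$.}\bigskip

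{\it Proof.} Put $q_b=0$ at the other points of $s\Z[i]$. Split the integral
(\ref{CP}) for $P(z)$ over the squares of side $s$ centered at the lattice
points. If $|z-b|\geq2s$, the contribution of the square centered at $b$
differs from $q_b(z)$ by $O(s^3|z-b|^{-1}+s^3|z-b|^{-2})$. Only $O(s^{-2})$
squares meet the support of $P$, so these errors add up to $O(s\log(2/s))$,
uniformly in $z$. There remains a bounded number of squares. Each of them
contributes $O(s)$ to the integral, and $q_b(z)=O(s)$ whenever
$|z-b|\geq s/9$. Both assertions follow.\qed\bigskip

{\it Proof of Theorem 5.1.} We may assume $R\leq2$. Fix a sequence
$R=\rho_0>\rho_1>\dots$ converging to $1$, and let
$A_n=\{\rho_{n+1}<|z|<\rho_n\}$. For $n\geq0$ choose
$P_n\in C_c^\infty(D(0,\rho_n))$ with $0\leq P_n\leq1$ and with $P_n=1$ in a
neighbourhood of $\ov{D(0,\rho_{n+1})}$. Thus $\db P_n$ has compact support
in $A_n$. The letter $C$ denotes the constant of Theorem 4.2.\medskip

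{\it The principal disks.} We choose by induction on $n\geq1$ a finite family
of disks in $A_n$ and a Laurent polynomial $h_n$. The functions $h_n$ serve
only to make the operator cyclic. We start with $h_0=0$.

At stage $n$, take first $\beta_n>0$ and then $m_n\geq2$ such that
\begin{equation}\label{beta}
\beta_n\Big(1+\max_{k<n}\ \max_{1\leq|z|\leq R}|h_k(z)|\Big)\leq2^{-n},
\end{equation}
\begin{equation}\label{mn}
4Cm_ne^{-m_n/3}\|\db P_n\|_\infty\leq\beta_n^2.
\end{equation}
Let $\Lambda_n,N_n$ be given by Theorem 4.2 for $m=m_n$. For $0<s_n\leq1$ put
$$
B_n=\{b\in s_n\Z[i];\ \db P_n(b)\neq0\},\qquad\Delta_b=D(b,s_n/3),
$$
$$
t_n=\beta_n^2s_n,\qquad\delta_n=\frac{t_n}{\sqrt{N_n}},\qquad
\lambda_n=\frac{s_n}{12m_n}.
$$
We fix $s_n$ so small that $\ov{\Delta_b}\subset A_n$ for $b\in B_n$, that
$\delta_n$ is below the threshold of Theorem 4.2, and that the bound in Lemma
5.2 for $P=P_n$ is at most $1/n$. The set $B_n$ has at most $25s_n^{-2}$
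points. The map $\zeta\mapsto b+\lambda_n\zeta$ carries $D(0,4m_n)$ onto
$\Delta_b$ and $D(0,m_n)$ onto $D(b,s_n/12)$. For $b\in B_n$ we set
$$
\chi_b(z)=\chi^{(m_n)}\Big(\frac{z-b}{\lambda_n}\Big),\qquad
g_b(z)=\exp\Big(-2\,\frac{z-b}{\lambda_n}\Big).
$$

Consider the union of the annulus $\{\rho_n\leq|z|\leq R\}$ and of the
disjoint disks $\ov{\Delta_b}$, $b\in B_n$. Its complement has only one
bounded component, and this component contains $0$. By Runge's theorem there
is a Laurent polynomial $h_n$ as close as we wish to $h_{n-1}$ on the annulus
and to $g_b$ on each $\ov{\Delta_b}$. We can thus arrange that
$|h_n-h_{n-1}|\leq2^{-n}$ on the annulus, and that
\begin{equation}\label{hn}
|h_n/g_b-1|<1/2\quad\text{on }\ov{\Delta_b},\qquad
(b\in B_1\cup\dots\cup B_n).
\end{equation}
This ends the induction. The sequence $h_n$ converges locally uniformly in
$\{1<|z|<R\}$ to an analytic function $h$, and $|g_b/h|\leq2$ on
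$\ov{\Delta_b}$. We write $B=\bigcup_nB_n$.\medskip

{\it The auxiliary disks.} Let $Z$ be the support, relative to $\{|z|>1\}$,
of the function $P_0-\sum_{b\in B}\chi_b$. This function vanishes on
$D(b,s_n/6)$ for $b\in B_n$. Hence $Z$ lies in the open set
$$
V=\{1<|z|<R\}\setminus\bigcup_n\bigcup_{b\in B_n}\ov{D(b,s_n/9)}.
$$
Cover each compact set $Z\cap\ov{A_n}$ by finitely many disks of radius less
than $2^{-n}$, which meet this set and have their closures in $V$. We obtain
a sequence of disks $U_j$, $j\geq1$. Choose $\omega_j\in C_c^\infty(U_j)$
with $\sum_j\omega_j=1$ on $Z$, and put
$\theta_j=\omega_j(P_0-\sum_b\chi_b)$. Then
\begin{equation}\label{part}
P_0=\sum_j\theta_j+\sum_b\chi_b\qquad\text{on }\{|z|>1\}.
\end{equation}
For each $\rho>1$, only finitely many of the disks $U_j,\Delta_b$ meet
$\{|z|\geq\rho\}$. Note also that the support of $\db P_0$ lies in $Z$.
Finally choose $\alpha_j>0$ with
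\begin{equation}\label{alpha}
\alpha_j\Big(1+\sup_k\ \max_{\ov{U_j}}|h_k|\Big)\leq2^{-j}.
\end{equation}

\medskip
{\it The perforation.} We call {\it holes} the disks
$$
D(b+\lambda_nw,\lambda_n\delta_n),\qquad(n\geq1,\ b\in B_n,\ w\in\Lambda_n).
$$
They lie in the disks $D(b,s_n/12)$, so they meet neither the disks $U_j$ nor
the supports of the functions $\db\chi_b$. Join the center of each hole to
the circle $|z|=3$ by a radial segment, and enlarge this segment to a thin
open rectangle with closure in $\{|z|>1\}$. Let $\Sigma$ be the union of the
rectangles.

A small neighbourhood of a given segment meets only finitely many of the
disks $U_j,\Delta_b$. We can therefore impose arbitrary positive upper bounds
on all the areas $|\Sigma\cap U_j|$ and $|\Sigma\cap\Delta_b|$ at once.
Indeed, it suffices to make the area of the $k$-th rectangle smaller than
$2^{-k}$ times each of the finitely many bounds which concern it. We require
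that
\begin{equation}\label{thin1}
|\Sigma\cap\Delta_b|\leq(4-\pi)\lambda_n^2t_n^2,\qquad(b\in B_n),
\end{equation}
\begin{equation}\label{thin2}
|\Sigma\cap U_j|<|U_j|,\qquad
16\pi\|\db^2\theta_j\|_\infty^2\,|\Sigma\cap U_j|\leq4^{-j}\alpha_j^2,
\end{equation}
\begin{equation}\label{thin3}
\sum_j\int_\Sigma|\db\theta_j|\,dA+\sum_b\int_\Sigma|\db\chi_b|\,dA<\infty.
\end{equation}
Let $\Gamma$ be the union of $\Sigma$ and of all holes. It is an open subset
of $\{|z|>1\}$, and (\ref{thin2}), (\ref{thin3}) remain true with $\Gamma$ in
place of $\Sigma$.\medskip

{\it The operator.} Let $b\in B_n$. The holes in $\Delta_b$ have total area
at most $\pi\lambda_n^2t_n^2$. By (\ref{thin1}), Theorem 4.2 applies to the
set $(\Gamma-b)/\lambda_n$, with $m=m_n$ and $t=t_n$. Let $S,x,y,y'$ be the
resulting operator and vectors, and define
$$
T_b=b+\lambda_nS,\qquad x_b=\frac{\beta_ns_n}{m_n}\,x,\qquad
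y_b=\frac{y}{12\beta_n},\qquad
y'_b=\big((g_b/h)(T_b)\big)^*\frac{y'}{12\beta_n}.
$$
Then $\sigma(T_b)\subset\ov{\Delta_b}\setminus\Gamma$ and $g_b(T_b)=e^{-2S}$.
By Theorem 4.2 and (\ref{vN}),
\begin{equation}\label{norms}
\|x_b\|,\ \|g_b(T_b)x_b\|,\ \|y_b\|,\ \|y'_b\|\ \leq\ C\beta_ns_n.
\end{equation}
The change of variable $z=b+\lambda_n\zeta$ multiplies the integral in
Theorem 4.2.b) by $\lambda_n$. Hence, for every Laurent polynomial $f$,
\begin{equation}\label{repb}
\la f(T_b)x_b,y_b\ra+\la f(T_b)h(T_b)x_b,y'_b\ra
=\int_\Gamma f\,\db\chi_b\,dA.
\end{equation}

Next, let $T_j$ be the operator attached to $\ov{U_j}\setminus\Gamma$. With
its vectors $\xi$ and $y(\psi)$, define
$$
x_j=\alpha_j\xi,\qquad
y_j=\alpha_j^{-1}\,y(\omega_j\db P_0-\db\theta_j),\qquad y'_j=0.
$$
For all but finitely many $j$ we have $\omega_j\db P_0=0$, and then
$\|y_j\|\leq2^{-j}$, by (\ref{thin2}) and Proposition 2.2.c). Since
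$\int f\,\db\theta_j\,dA=0$, Proposition 2.2.b) gives
\begin{equation}\label{repj}
\la f(T_j)x_j,y_j\ra=\int_{\C\setminus\Gamma}f\omega_j\,\db P_0\,dA
+\int_\Gamma f\,\db\theta_j\,dA.
\end{equation}

Let the index $\iota$ run through the disjoint union of the two index sets,
and put
$$
\widehat T=\bigoplus T_\iota,\qquad X=\bigoplus x_\iota,\qquad
\widehat Y=\bigoplus y_\iota,\qquad\widehat Y'=\bigoplus y'_\iota.
$$
These vectors are well defined, because
$\sum_n\sum_{b\in B_n}\beta_n^2s_n^2\leq25\sum_n\beta_n^2<\infty$. The
operator $\widehat T$ is pure hyponormal. In view of (\ref{res}), its
spectrum lies in the compact set $\{1\leq|z|\leq R\}\setminus\Gamma$, so that
$\|\widehat T\|\leq R$ and $\|\widehat T^{-1}\|\leq1$. We define
$$
H=[X]_{\widehat T},\qquad T=\widehat T|_H.
$$
Thus $T$ is cyclic and pure hyponormal.\medskip

{\it One vector.} Let $v=\bigoplus v_\iota\in H$. Then $v_b\in[x_b]_{T_b}$
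for every $b\in B$. For $b\in B_n$, let $c$ be the probability vector which
Theorem 4.2.c) assigns to $v_b$, and let $\mu_b$ have mass $c_w$ at the point
$b+\lambda_nw$. Form the functions $q_b$ of Lemma 5.2, with $P=P_n$ and
$s=s_n$, and let $Q_n=\sum_{b\in B_n}q_b$. By (\ref{mn}),
\begin{equation}\label{own}
\|q_b(T_b)v_b\|\leq\frac{s_n^2\|\db P_n\|_\infty}{\pi\lambda_n}\cdot
\frac{Ce^{-m_n/3}}{t_n}\,\|v_b\|\leq\|v_b\|.
\end{equation}

If $\iota\notin B_n$, the closed disk with index $\iota$ misses the disks
$D(b,s_n/9)$, $b\in B_n$. On it $Q_n$ is analytic and $|Q_n-P_n|\leq1/n$, so
that $\|Q_n(T_\iota)\|\leq2$ by (\ref{vN}). If $b\in B_n$, the second
estimate of Lemma 5.2 gives in the same way $\|(Q_n-q_b)(T_b)\|\leq2$.
Together with (\ref{own}), this proves
$$
\|Q_n(T_\iota)v_\iota\|\leq3\|v_\iota\|\qquad\text{for all $n$ and $\iota$.}
$$
For fixed $\iota$ and large $n$, the function $P_n$ vanishes on the disk with
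index $\iota$, whence $\|Q_n(T_\iota)\|\leq1/n$. By dominated convergence and
by Lemma 5.2, respectively,
\begin{equation}\label{cut}
Q_n(\widehat T)v\to0,\qquad\max_{|z|\leq1}|Q_n(z)-1|\leq1/n.
\end{equation}

The poles of $Q_n$ are centers of holes. The rectangles connect them to
infinity outside $\ov{D(0,R)}\setminus\Gamma$. The rational function
$r_n(z)=(Q_n(0)-Q_n(z))/z$ has no other poles. By Runge's theorem,
$r_n(\widehat T)$ is therefore a norm limit of polynomials in $\widehat T$,
and $r_n(\widehat T)v\in[v]_T$. On the other hand (\ref{cut}) shows that
$$
r_n(\widehat T)v=Q_n(0)\widehat T^{-1}v-\widehat T^{-1}Q_n(\widehat T)v
\longrightarrow\widehat T^{-1}v.
$$
Hence $\widehat T^{-1}v\in[v]_T\subset H$. It follows that $T$ is invertible,
that $T^{-1}=\widehat T^{-1}|_H$, and that a) holds.\medskip

{\it Two vectors.} By what we have just proved, $h_k(\widehat T)X\in H$ for
all $k$. Let $b\in B_n$. We use (\ref{vN}) and (\ref{norms}), together with
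(\ref{beta}) if $k<n$ and with (\ref{hn}) if $k\geq n$, and we obtain
$$
\sup_k\|h_k(T_b)x_b\|\leq2C\,2^{-n}s_n.
$$
Similarly, (\ref{alpha}) gives $\sup_k\|h_k(T_j)x_j\|\leq2^{-j}$. These
bounds are square summable. Therefore $h_k(\widehat T)X$ converges to the
vector $X'=\bigoplus h(T_\iota)x_\iota$, and $X'\in H$.

Let $Y,Y'$ be the orthogonal projections of $\widehat Y,\widehat Y'$ onto
$H$, and let $f$ be a Laurent polynomial. We add all the relations
(\ref{repb}) and (\ref{repj}). Since $f$ is bounded on $\{1\leq|z|\leq R\}$,
condition (\ref{thin3}) allows us to sum under the integral over $\Gamma$.
With (\ref{part}) we get
$$
\Phi(f(T))=\int_{\C\setminus\Gamma}f\,\db P_0\,dA
+\int_\Gamma f\,\db P_0\,dA=\int f\,\db P_0\,dA.
$$
The last integral is zero if $f$ is a polynomial. For $f(z)=1/z$ it equals
$-\pi P_0(0)=-\pi$, by (\ref{CP}). This is b), and Theorem 5.1 is
established.\qed\bigskip

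The same operator shows that the representation of functionals proved in [OT]
does not extend to the hyponormal class.

\stat{Corollary 5.3.} {\it For the operator $T$ of Theorem 5.1, the map
$p(T)\mapsto p(0)$ extends to a weakly continuous functional on
$\mathcal W(T)$. This functional is a sum of two functionals of the form
$A\mapsto\la Av,y\ra$, but it is not itself of this form.}\bigskip

{\it Proof.} We have $p(0)=-\Phi(p(T)T^{-1})/\pi$, which gives the first two
assertions. Suppose that $p(0)=\la p(T)v,y\ra$ for all polynomials $p$. Then
$\la v,y\ra=1$ and $y$ is orthogonal to $[Tv]_T$. But $v\in[Tv]_T$ by Theorem
5.1.a), a contradiction.\qed

\stat{Corollary 5.4.} {\it Let $T$ be the operator constructed above and let
$T_0$ be any contraction. Every invariant subspace of $T\oplus T_0$ is the
direct sum of an invariant subspace of $T$ and one of $T_0$. However, if
$T_0$ is the unilateral shift, or the zero operator on $\C$, then
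$0\oplus I\notin\mathcal W(T\oplus T_0)$.}\bigskip

{\it Proof.} Given a vector $v\oplus v_0$, take the functions $Q_n$ of
(\ref{cut}). The spectrum of $\widehat T\oplus T_0$ lies in
$\ov{D(0,R)}\setminus\Gamma$, so $Q_n(\widehat T\oplus T_0)$ is a norm limit
of polynomials in this operator. By von Neumann's inequality $Q_n(T_0)\to I$.
Hence $0\oplus v_0\in[v\oplus v_0]_{T\oplus T_0}$, which proves the first
assertion. In the two cases mentioned there is a vector $e$ with
$p(0)=\la p(T_0)e,e\ra$. If a net of polynomials satisfied $p(T)\to0$ and
$p(T_0)\to I$ weakly, then $p(0)$ would tend to $1$, and also to $0$ by
Corollary 5.3.\qed

\stat{Remark 5.5.} The operator $T$ is a restriction of a direct sum of
operators with rank-one self-commutator. The restriction is used in an
essential way: it is what makes the left hand side of (\ref{glue})
independent of $a$, and so produces a single analytic function $F$. It also
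destroys our control of the rank of $[T^*,T]$. Thus we do not decide whether
hyponormal operators with a self-commutator of finite rank are reflexive. Nor
do we decide whether $T\oplus T$ is reflexive for every hyponormal $T$.

\end{document}
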